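\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\wk}[1]{{:}#1{:}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\aav}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\se}{\mathsf e}
\newcommand{\sg}{\mathsf g}
\newcommand{\st}{\mathsf s}
\newcommand{\su}{\mathsf u}
\newcommand{\sj}{\mathsf j}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\noindent{\LARGE\bf Long-time tails and the divergence of the bulk viscosity in the thermal $P(\phi)_2$ model\par}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\small\noindent{\bf Abstract.}
We study, without perturbation theory, the large time behaviour of spatially integrated correlation functions in the equilibrium states of a self-interacting scalar field in two spacetime dimensions. For every polynomial interaction, of any strength, and for every temperature outside a discrete set, we prove that the Kubo formula for the bulk viscosity diverges. Moreover, the stress correlation function entering that formula is not $O(t^{-a})$ for any $a>\sqrt3-1\approx0.732$. The exponent predicted by fluctuating hydrodynamics is $2/3$. The temperatures which are left out are the critical points of $\beta^2(1-c^2)$, where $c$ is the speed of sound. No ergodic, kinetic or hydrodynamic hypothesis is made. We construct the stress tensor and derive its Ward identities in imaginary time, and we pass to real time by means of non-commutative $L^p$ spaces. If the stress correlations decayed fast, the intensity of long sound waves would be almost conserved for times much larger than their wavelength. This is shown to be incompatible with the static correlation between that intensity and the stress.\par}

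\section{Introduction}

Thermal field theory has two traditional formulations \cite{Le00}. The Matsubara formalism gives static quantities such as the pressure. The real time formalism is needed to describe relaxation, and in particular to compute transport coefficients. By the formulae of Kubo \cite{Ku57}, these are integrals of equilibrium correlation functions over all of space and time, see \cite{Je95} for scalar fields. Their existence depends on how fast spatially integrated correlations decay.

In perturbative algebraic quantum field theory, equilibrium states were constructed by Fredenhagen and Lindner \cite{FL14}. Braga de G\'oes Vasconcellos, Drago and Pinamonti \cite{BDP20} related that construction to the two traditional formalisms. In their analysis too the decisive property is clustering in time. It holds for interactions confined to a bounded region and fails, order by order, once the interaction is integrated over all of space \cite{DFP18}. Formal power series cannot tell how the exact theory behaves at large times. One expects a spatially integrated observable to keep a constant correlation, due to its component along the conserved energy. The question is how fast the remainder decays.

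\bigskip
We address this question for the $P(\phi)_2$ model, whose translation invariant KMS state $\omega$ was constructed at every inverse temperature $\beta$ by H\o egh-Krohn \cite{HK74} and by G\'erard and J\"akel \cite{GJ05}. Let $\varepsilon(\beta)$ and $p(\beta)$ be the energy density and the pressure, that is, the expectation values of the diagonal components of the stress tensor. Put $\chi=-\varepsilon'$ and let $c^2=p'/\varepsilon'$ be the square of the {\bf speed of sound}. The trace $\Theta$ of the stress tensor is a Wick polynomial, see \eqref{eq:Theta}. The function we study is
\begin{equation}\label{eq:C}
\mathcal C(t)=\int dx\,\Big(\omega\big(\Theta(0,0)\,\Theta(t+i\beta/2,x)\big)-\omega(\Theta)^2\Big)-\chi(1-c^2)^2=\int e^{itE}\mu(dE).
\end{equation}
The subtracted constant is the contribution of the energy, and $\mu$ is a finite, positive and even measure. The shift by $i\beta/2$ is only a convenience, since other operator orderings multiply $\mu$ by a continuous function equal to $1$ at $E=0$. The {\bf bulk viscosity}, which is the only transport coefficient of a neutral relativistic fluid in one space dimension, is the limit for $\lambda\downarrow0$ of
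\begin{equation}\label{eq:zeta}
\zeta(\lambda)=\beta\int_0^\infty e^{-\lambda t}\,\mathcal C(t)\,dt=\beta\int\frac{\lambda}{\lambda^2+E^2}\,\mu(dE).
\end{equation}

Since the discovery of long-time tails \cite{AW70}, such limits have been expected to be infinite in one dimension \cite{FNS77,NR02}. Nonlinear fluctuating hydrodynamics predicts that pairs of sound waves produce a tail $t^{-2/3}$ \cite{vB12,Sp14}. The corresponding prediction for two-dimensional quantum field theories is discussed in \cite{DFKW22}. Proofs of divergence are available for dynamics with noise, see for instance \cite{LQSY04,BBO06}, and for integrable systems, where additional conserved charges prevent any decay. For general Hamiltonian systems, Prosen \cite{Pr14} and Doyon \cite{Do22a} obtained finite lower bounds on transport coefficients from observables quadratic in conserved densities, see also \cite{MDY20}. In \cite{Do22a} the superdiffusive exponents are recovered under clustering assumptions modelled on the expected behaviour. We know of no unconditional proof of divergence for a Hamiltonian system which is not integrable.

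\bigskip
In this paper we prove the following. Let the interaction be any polynomial of even degree at least four with positive leading coefficient, and let
\begin{equation}\label{eq:G}
G(\beta)=\frac{\chi}{\beta^2}\,\frac{d}{d\beta}\Big[\beta^2(1-c^2)\Big].
\end{equation}
The zeros of $G$ form a discrete subset of $(0,\infty)$ (Theorem \ref{th:G}). At every other $\beta$,
\begin{equation}\label{eq:main}
\lim_{\lambda\downarrow0}\zeta(\lambda)=\infty,\qquad\qquad
\limsup_{t\to\infty}t^a|\mathcal C(t)|=\infty\quad\text{for every }a>\sqrt3-1
\end{equation}
(Theorems \ref{th:div} and \ref{th:power}).

As in \cite{LQSY04,Pr14,Do22a}, we test the current against a quadratic observable, namely the square of a sound wave of length $\ell$. Finite speed of propagation makes this observable almost conserved for times of order $\ell$, which yields a finite lower bound on $\zeta$. To go further we use the fact that, in the frame moving with the wave, its rate of change is governed by the very current whose correlation function is $\mathcal C$. Decay of $\mathcal C$ therefore prolongs its life, and a longer life forces a slower decay of $\mathcal C$. The exponent $\sqrt3-1$ is the fixed point of this comparison. Averaging the current in time before taking the long wavelength limit is an idea which also underlies the derivation of the linearised Euler equations in \cite{Do22b}.

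\bigskip
Section \ref{sec:model} recalls the model and relates Euclidean random variables to real time observables. In section \ref{sec:main} we construct the stress tensor and prove \eqref{eq:main} under the condition that a certain third cumulant is not zero. In section \ref{sec:G} this cumulant is identified with \eqref{eq:G} and its zeros are studied.

\section{Introduction to the thermal $P(\phi)_2$ model}\label{sec:model}

Fix $m>0$ and a real polynomial $P$ of even degree $n\geq4$ with positive leading coefficient, and put $U(\phi)=\frac12m^2\phi^2+P(\phi)$. All Wick products refer to the vacuum covariance, the kernel $C_0$ of $(-\Delta+m^2)^{-1}$ on $\R^2$. In this way the Lagrangian does not depend on the temperature. For a polynomial $Q$ we write $\wk Q(f)=\int f(z)\wk{Q(\phi(z))}\,dz$.

Let $S_\beta$ be the circle of length $\beta$ and let $z=(\tau,x)\in S_\beta\times\R$. If $\nu^0$ is the Gaussian measure with covariance $(-\Delta+m^2)^{-1}$ on this cylinder, the {\bf Euclidean thermal measure} is
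\[
d\nu=\lim_{l\to\infty}\frac1{Z_l}\exp\Big(-\int_{S_\beta\times[-l,l]}\wk{P(\phi(z))}\,dz\Big)\,d\nu^0 .
\]
It is invariant under translations and under the reflections of $\tau$ and of $x$. Expectations are denoted by $\av{\cdot}$, cumulants by $\av{X_1;\dots;X_k}$ and translates by $X_{\tau,x}$. A random variable is supported in a region if it depends only on the field in that region. It is {\bf local} if it has compact support and finite moments of all orders. A {\bf cylinder function} is a smooth function, with polynomially bounded derivatives, of finitely many $\phi(f_i)$ with $f_i\in C_0^\infty$.

We use the following standard properties of the construction, for which we refer to \cite{HK74,GJ05,JR14} and to the books \cite{Si74,GJ87}. The bounds are locally uniform in $\beta$ and in the coefficients of $P$.

\begin{enumerate}
\item[(a)] {\bf Nelson symmetry.} The Hamiltonian $H=H_0+\int_{S_\beta}\wk P\,d\tau$ of the model on the circle is bounded below, and its lowest eigenvalue is simple and isolated. We normalise this eigenvalue to $0$ and call $\gamma>0$ the gap. Let $K$ generate the rotations of the circle. If $X,Y\in L^2(\nu)$ are centred and supported in $x\le0$ and $x\geq0$ respectively, then
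\begin{equation}\label{eq:nelson}
\av{X\,Y_{\tau,x}}=(\Psi_X,e^{-xH+i\tau K}\Psi_Y),\qquad x\geq0 .
\end{equation}
Here $\Psi_X$ is orthogonal to the ground state and $\|\Psi_X\|\le\|X\|_{L^2(\nu)}$, and the same holds for $\Psi_Y$.

\item[(b)] {\bf Integration by parts.} On every bounded slab $\nu$ has a density with respect to $\nu^0$ which lies in $L^q$ for all $q<\infty$. If $D_h$ is the derivative in the direction $h\in C_0^\infty$, then
\begin{equation}\label{eq:ibp}
\av{\phi((-\Delta+m^2)h)\,F}=\av{D_hF}-\av{\wk{P'}(h)\,F}
\end{equation}
for products $F$ of cylinder functions and smeared Wick polynomials. By density, $F$ may contain a further factor in $L^2(\nu)$ supported away from $h$.

\item[(c)] {\bf Variation of the interaction.} The expectation of a cylinder function $F$ is continuously differentiable in the coefficients of $P$. Its derivative in the direction $Q$ is $-\int\av{\wk{Q(\phi(z))};F}\,dz$.
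\end{enumerate}

The operator $K$ commutes with $H$, annihilates the ground state and satisfies $|K|\le H_0\le2H+\text{const}$. Hence $|K|\le vH$ for some $v<\infty$. Splitting a family of points at its largest gap and using \eqref{eq:nelson}, one sees that cumulants of translates of local variables decay exponentially in the diameter of the family. Consequently, if $X$ is local and centred and $X(f)=\int f(x)X_{0,x}\,dx$, then for $\ell\geq1$ and $q<\infty$
\begin{equation}\label{eq:moments}
\|X(f)\|_{L^q(\nu)}\le C_{q,X}\,\ell^{1/2}\|f\|_\infty\qquad\text{if }\supp f\subset[-\ell,\ell].
\end{equation}

Let $\rho$ be a smooth radial probability density supported in the unit disc, and let $\rho_\kappa=\kappa^{-2}\rho(\cdot/\kappa)$. A subscript $\kappa$ on any other function or on $\phi$ denotes convolution with $\rho_\kappa$. We need one more fact.

\begin{enumerate}
\item[(d)] Suppose that $w^\kappa\to w$ in $L^q$ for some $q>1$, with supports in a fixed compact set, and let each $\phi^{(i)}$ be either $\phi$ or $\phi_\kappa$. Then $\int w^\kappa(y_1,\dots,y_k)\prod_i\wk{Q_i(\phi^{(i)}(y_i))}\,dy$ converges in every $L^s(\nu)$, $s<\infty$, as $\kappa\to0$. The limit depends only on $w$ and on the polynomials $Q_i$.
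\end{enumerate}
Indeed, by Wick's theorem the second moments under $\nu^0$ are integrals of two such kernels against products of covariances. The covariances have logarithmic singularities and converge locally in every $L^s$. H\"older's inequality, hypercontractivity and (b) give the claim.

\subsection{Time translations and the passage to real time}

By \cite{KL81,GJ05}, $\nu$ is the path space measure of a KMS system. There are a von Neumann algebra $\M$ containing the bounded functions of the time-zero field, spacetime translations $\alpha_{t,x}$, and an invariant faithful normal state $\omega$ which is $\beta$-KMS for $\alpha_{t,0}$.

We use the Haagerup spaces $L^s(\M)$, see \cite{PX03}, in which one computes as in the Schatten classes. H\"older's inequality holds, and $\omega=\tr(d\,\cdot)$ for a positive $d\in L^1(\M)$ which replaces the Gibbs density matrix. The translations act on $L^s(\M)$, $s<\infty$, as a strongly continuous group of isometries, with $\alpha_{t,0}(A)=d^{-it/\beta}Ad^{it/\beta}$. The Hilbert space of $\omega$ is $L^2(\M)$, and there we write $\alpha_{t,0}=e^{itL}$. For bounded functions $A_i$ of the time-zero field and $\tau_1\le\dots\le\tau_k\le\tau_1+\beta$,
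\begin{equation}\label{eq:KL}
\av{A_1(\tau_1)\cdots A_k(\tau_k)}=\tr\big(d^{1-(\tau_k-\tau_1)/\beta}A_1d^{(\tau_2-\tau_1)/\beta}A_2\cdots A_k\big).
\end{equation}

Let $s$ be an even integer. To $X=A_1(\tau_1)\cdots A_k(\tau_k)$ with all $|\tau_i|\le\beta/2s$ we associate
\[
[X]_s=d^{\frac1{2s}+\frac{\tau_1}\beta}A_1\,d^{\frac{\tau_2-\tau_1}\beta}A_2\cdots A_k\,d^{\frac1{2s}-\frac{\tau_k}\beta}\in L^s(\M),
\]
and we extend by linearity. By \eqref{eq:KL}, $\|[X]_s\|_s^s$ is the expectation of a product of $s$ copies of $X$ placed around the circle, every second one being reflected and conjugated. Hence
\begin{equation}\label{eq:contr}
\|[X]_s\|_s\le\|X\|_{L^s(\nu)},
\end{equation}
and the map extends to all $X\in L^s(\nu)$ supported in $|\tau|\le\beta/2s$.

Fix an even integer $N\geq6$. We call a local variable {\bf thin} if it is supported in $|\tau|<\beta/4N$, and we then write $X$ also for $[X]_N$. We make two observations.

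First, if a thin variable is orthogonal to all variables supported outside that strip, the formula for the norm shows that $[X]_N=0$. Second, for small $\tau$ we have $[X_{\tau,0}]_N=d^{1/4N+\tau/\beta}[X]_{2N}\,d^{1/4N-\tau/\beta}$. This expression is analytic in $\tau$ and equals $\alpha_{t,0}[X]_N$ at $\tau=-it$. A linear differential equation among thin variables which holds at separated points therefore becomes an equation in $L^N(\M)$, with $\partial_\tau$ replaced by $i\partial_t$.

For $X,Y\in L^N(\M)$ and $2\le s\le N$ we put
\[
X_{(s)}=d^{\frac1{2s}-\frac1{2N}}Xd^{\frac1{2s}-\frac1{2N}},\qquad\|X\|_{(s)}=\|X_{(s)}\|_s,\qquad X\star Y=X_{(4)}Y_{(4)}\in L^2(\M).
\]
The product $\star$ commutes with the translations. For thin variables, $X_{(2)}=[X]_2$ and $X\star Y=[X_{-\beta/8,0}\,Y_{\beta/8,0}]_2$.

\begin{proposition}\label{pr:product}
Let $\vartheta=2/(N-2)$. For $X,Y\in L^N(\M)$,
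\[
\|e^{-L^2}(X\star Y)\|+\|e^{-L^2}(Y\star X)\|\le C\,\|X\|_{(2)}^{1-\vartheta}\,\|X\|_{(N)}^{\vartheta}\,\|Y\|_{(N)} .
\]
\end{proposition}
\begin{proof}
Let $1/s=1/2-1/N$ and $y=1/8-1/2N$. Then $X\star Y=d^yXd^{2y}Yd^y$ and $X_{(s)}=d^{2y}Xd^{2y}$, so that
\[
e^{-\beta yL}(X\star Y)=X_{(s)}Y,\qquad e^{\beta yL}(Y\star X)=YX_{(s)} .
\]
The operators $e^{-L^2\pm\beta yL}$ are bounded, and by H\"older's inequality both right hand sides have norm at most $\|X\|_{(s)}\|Y\|_{(N)}$. The symmetrically embedded spaces form a complex interpolation scale \cite{Ko84}. Since $1/s=(1-\vartheta)/2+\vartheta/N$, this gives $\|X\|_{(s)}\le\|X\|_{(2)}^{1-\vartheta}\|X\|_{(N)}^\vartheta$.
\end{proof}

The next estimate is the only form of causality that we need. Its proof uses Nelson symmetry in the same way as the proof of the relativistic KMS condition in \cite{JR14}.

\begin{proposition}\label{pr:cone}
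Let $X,Y\in L^2(\nu)$ be centred and supported in a compact subset of $\{|\tau|<\beta/4,\ |x|\le R\}$. Then $W_{XY}(t,x):=([X]_2,\alpha_{t,x}[Y]_2)$ satisfies
\begin{equation}\label{eq:cone}
|W_{XY}(t,x)|\le\min\big\{1,e^{-\gamma(|x|-2R-v|t|)}\big\}\,\|X\|_{L^2(\nu)}\|Y\|_{L^2(\nu)} .
\end{equation}
\end{proposition}
\begin{proof}
The bound by $1$ follows from \eqref{eq:contr}. Let $x>2R$, the case $x<-2R$ being symmetric. The function $W_{XY}(\cdot,x)$ is analytic in a strip around the real axis. For small real $\tau$ we have $W_{XY}(i\tau,x)=\av{X^\circ\,Y_{\tau,x}}$, where $X^\circ$ is the image of $\overline X$ under $\tau\mapsto\beta/2-\tau$. By \eqref{eq:nelson} and $|K|\le vH$, analytic continuation gives
\[
W_{XY}(t,x)=(\Psi,e^{-(x-2R)H+tK}\Psi')\qquad\text{for }v|t|<x-2R .
\]
Both vectors are orthogonal to the ground state, and \eqref{eq:cone} follows.
\end{proof}

For such variables we define {\bf spectral measures at wave number $k$} by
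\[
\int dx\,e^{-ikx}\,W_{XY}(t,x)=\int e^{itE}\mu_{XY}(dE|k).
\]
For $X=Y$ the left hand side is continuous in $(t,k)$. It is positive definite in $t$, being the limit of $l^{-1}(\xi_l,e^{itL}\xi_l)$ with $\xi_l=\int_0^le^{-ikx}\alpha_{0,x}[X]_2\,dx$. Bochner's theorem and polarisation then provide the measures, which obey the Schwarz inequality. Their total mass is bounded uniformly in $k$. We abbreviate $\mu_{XY}=\mu_{XY}(\cdot|0)$ and $\mu_X=\mu_{XX}$. Variables appearing as subscripts of $W$ or $\mu$ are always understood to be centred.

\subsection{Change of temperature}

Let $\phi$ be distributed according to the measure at inverse temperature $s\beta$. Then $\phi(s\,\cdot)$ lives on $S_\beta\times\R$, with mass $sm$ and interaction $s^2P$. The vacuum covariances of masses $m$ and $sm$ differ by $(\log s)/2\pi$ at the origin, and a change of mass is a quadratic perturbation of $H$. Thus $\phi(s\,\cdot)$ is distributed as in the model at inverse temperature $\beta$ with $U$ replaced by
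\[
U_s=s^2\exp\Big(\frac{\log s}{4\pi}\,\partial_\phi^2\Big)U .
\]
The derivative at $s=1$ defines the {\bf trace}
\begin{equation}\label{eq:Theta}
\Theta=2\,\wk{U(\phi)}+\frac1{4\pi}\,\wk{U''(\phi)},\qquad\theta(\beta):=\av{\Theta(z)} .
\end{equation}
For a vector field $\xi$, let $\delta_\xi$ be the derivation with $\delta_\xi\phi=\xi\cdot\partial\phi$. A cylinder function $F$ supported in a time interval shorter than $\beta$ is defined for all nearby temperatures. Differentiation in $s$ and (c) give
\begin{equation}\label{eq:scaling}
\beta\,\partial_\beta\av F+\av{\delta_{(\tau,x)}F}=-\int_{S_\beta\times\R}\av{\Theta(z);F}\,dz .
\end{equation}

\begin{proposition}\label{pr:theta}
The function $\theta$ is real analytic on $(0,\infty)$, and $\limsup_{\beta\to0}\theta(\beta)=+\infty$.
\end{proposition}
\begin{proof}
We rescale to the circle of length one, and in this proof $H_0$ is the free Hamiltonian of mass $m$ on that circle. Let $H_{00}=H_0-\frac12m^2\int\wk{\phi^2}$, and let $\mathcal E(\beta)$ be the lowest eigenvalue of $H_{00}+\int\wk{U_\beta}$. Each $\int\wk{\phi^k}$ with $k\le n$ is form bounded relative to this operator, because small changes of the coefficients preserve semiboundedness. The eigenvalue is simple and isolated, so analytic perturbation theory shows that $\mathcal E$ is analytic. The first order formula gives $\mathcal E'=\beta\theta$.

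Up to a constant, $H_{00}$ is the massless Hamiltonian. It consists of a free particle, the constant mode, and of oscillators of frequencies $2\pi|j|$, $j\neq0$. Let $\mathcal E_0$ be its infimum. Adding $\frac12\sigma^2\int\wk{\phi^2}$ raises the infimum by $\sigma/2+O(\sigma^2)$. The coefficients of $U_\beta$ tend to $0$, so fixed trial vectors give $\limsup_{\beta\to0}\mathcal E(\beta)\le\mathcal E_0$.

For a lower bound write $U_\beta=\beta^2(m^2\phi^2+Q_\beta)$. The polynomial $Q_\beta$ has the leading coefficient of $P$, and its other coefficients are $O(|\log\beta|^{n/2})$. The constant in Nelson's lower bound grows at most polynomially with the lower order coefficients \cite[\S8.6]{GJ87}. Hence $H_0+\int\wk{Q_\beta}\geq-o(1/\beta)$, and
\[
H_{00}+\int\wk{U_\beta}=(1-\beta^2)H_{00}+\frac{\beta^2m^2}2\int\wk{\phi^2}+\beta^2\Big(H_0+\int\wk{Q_\beta}\Big)\geq\mathcal E_0+\frac{m\beta}2-o(\beta).
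\]
If $\theta$ were bounded above near $0$, integration of $\mathcal E'=\beta\theta$ would give $\mathcal E(\beta)\le\mathcal E_0+C\beta^2$, a contradiction.
\end{proof}

\section{Large time behaviour of the stress correlations}\label{sec:main}

We first construct the stress tensor in imaginary time and express its integrated cumulants through $\varepsilon$ and $p$. We then estimate the lifetime of the square of a sound wave, and deduce the two statements in \eqref{eq:main}.

\subsection{The stress tensor and its Ward identity}

The indices $0,1$ refer to $\tau,x$, and braces denote the traceless symmetric part of a tensor. Let $\Theta^\kappa$ be \eqref{eq:Theta} with $\phi_\kappa$ in place of $\phi$. The regularised Euclidean {\bf stress tensor} is
\[
T^\kappa_{\mu\nu}=\{\partial_\mu\phi_\kappa\,\partial_\nu\phi_\kappa\}-\tfrac12\delta_{\mu\nu}\Theta^\kappa .
\]
It has no limit as a random variable. We replace it by a variable which does have one, and which has the same correlations at separated points.

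\begin{proposition}\label{pr:T}
Let $0<r<\beta/8$. There are local variables $T_{\mu\nu}(f)$, $f\in C_0^\infty$, supported within distance $2r$ of $\supp f$, with the following properties.
\begin{enumerate}
\item[(i)] $T_{\mu\nu}$ is symmetric and covariant under translations and reflections, and $T_{00}+T_{11}=-\Theta$. Its expression in terms of $\phi$ does not depend on $\beta$. Its moments are bounded in terms of $\|f\|_{C^1}$ and of the diameter of $\supp f$.
\item[(ii)] If the $2r$-neighbourhoods of the $\supp f_i$ are separated from each other and from the support of $F\in L^2(\nu)$, then $\av{F\prod_iT^\kappa_{\mu_i\nu_i}(f_i)}\to\av{F\prod_iT_{\mu_i\nu_i}(f_i)}$ as $\kappa\to0$.
\item[(iii)] Let $F$ be a cylinder function and $\xi$ a smooth compactly supported vector field. If $\{\partial_\mu\xi_\nu\}$ is supported at distance larger than $2r$ from the support of $F$, then
\begin{equation}\label{eq:ward}
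\av{F\,T_{\mu\nu}(\partial_\mu\xi_\nu)}=\av{\delta_\xi F}.
\end{equation}
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Gamma$ be the product of $C_0$ with a smooth radial cut-off which equals $1$ near the origin and is supported in $|z|\le r$. Then $(-\Delta+m^2)\Gamma=\delta-\Sigma$ with $\Sigma$ smooth and radial. For $\kappa<r$ we apply \eqref{eq:ibp} with $h_{\mu,z}=(\partial_\mu\Gamma_\kappa)(z-\cdot)$ and obtain
\begin{equation}\label{eq:smooth}
\av{\partial_\mu\phi_\kappa(z)\,F}=\av{A^\kappa_\mu(z)F}+\av{D_{h_{\mu,z}}F},\qquad
A_\mu^\kappa:=\partial_\mu\Sigma_\kappa*\phi-\partial_\mu\Gamma_\kappa*\wk{P'} .
\end{equation}
Using \eqref{eq:smooth} twice, we see that in correlations with variables supported further than $2r$ away, $\{\partial_\mu\phi_\kappa\partial_\nu\phi_\kappa\}$ may be replaced by
\begin{equation}\label{eq:tt}
\{A^\kappa_\mu A^\kappa_\nu\}-\{\partial_\mu\Gamma_\kappa\,\partial_\nu\Gamma_\kappa\}*\wk{P''} .
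\end{equation}
The constants produced by the contractions are multiples of $\delta_{\mu\nu}$, by radial symmetry, and drop out.

Since $\partial\Gamma_\kappa\to\partial\Gamma$ in $L^q$ for $q<2$, the variable $A^\kappa_\mu(z)$ converges in every $L^s(\nu)$ by (d). The kernel $\{\partial_\mu\Gamma_\kappa\partial_\nu\Gamma_\kappa\}$ is bounded by $C|z|^{-2}$, converges for $z\neq0$ and has integral zero. Its convolution with $f$ therefore converges uniformly and is bounded by $C\|f\|_{C^1}$. Thus \eqref{eq:tt}, smeared with $f$, converges in every $L^s(\nu)$. We define $T_{\mu\nu}(f)$ as this limit minus $\frac12\delta_{\mu\nu}\Theta(f)$. This proves (i) and (ii).

For (iii) we start from the identity
\[
\int\partial_\mu\xi_\nu\{\partial_\mu\phi_\kappa\partial_\nu\phi_\kappa\}=\int(\xi\cdot\partial\phi_\kappa)(-\Delta+m^2)\phi_\kappa+\frac{m^2}2\int\dv\xi\;\wk{\phi_\kappa^2},
\]
where the Wick ordering is allowed because $\int\dv\xi=0$. We multiply by $F$ and apply \eqref{eq:ibp}, with $h=\rho_\kappa(z-\cdot)$, to the first term on the right. The derivative of $\partial\phi_\kappa(z)$ vanishes by parity, and the derivative of $F$ gives a term converging to $\av{\delta_\xi F}$. The remaining term is $-I(B)$, where
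\[
I(B)=\int dz\,\xi_\mu(z)\av{F\,\partial_\mu\phi_\kappa(z)\,B(z)},\qquad B=\rho_\kappa*\wk{P'(\phi)} .
\]
For $\tilde B=\wk{P'(\phi_\kappa)}$, the chain rule gives $I(\tilde B)\to-\av{F\,\wk P(\dv\xi)}$. We evaluate $I(B-\tilde B)$ with \eqref{eq:smooth}. The terms containing $A^\kappa_\mu F$ or $D_{h_{\mu,z}}F$ have the same limit for $B$ and for $\tilde B$, by (d). Moreover $D_{h_{\mu,z}}\tilde B(z)=0$ by parity. We are left with
\[
\int dz\,\xi_\mu(z)D_{h_{\mu,z}}B(z)=\wk{P''}(g^\kappa),\qquad g^\kappa(y)=\int\xi_\mu(y+z)\,\rho_\kappa(z)\,\partial_\mu\Gamma_\kappa(z)\,dz .
\]
Let $M(z)$ be the mass of $\rho_\kappa$ in the disc of radius $|z|$. By Gauss' theorem, $z\cdot\partial\Gamma_\kappa(z)=-M(z)/2\pi+o(1)$ for $|z|\le\kappa$. Also $\int\rho_\kappa M=1/2$. A Taylor expansion of $\xi$ now shows that $g^\kappa\to-\dv\xi/8\pi$ uniformly. Altogether,
\[
\Big\langle F\int\partial_\mu\xi_\nu\{\partial_\mu\phi_\kappa\partial_\nu\phi_\kappa\}\Big\rangle\longrightarrow\av{\delta_\xi F}+\tfrac12\av{F\,\Theta(\dv\xi)} .
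\]
Under the support condition we may make the replacement \eqref{eq:tt} on the left, and we get \eqref{eq:ward}.
\end{proof}

\subsection{Conserved densities and thermodynamics}

Let $b\geq0$ be an even test function of one variable with integral one. We take $r$ and the support of $b$ so small that the {\bf energy density}, the {\bf momentum density} and the {\bf stress},
\[
\se=-T_{00}(b\otimes b),\qquad\sg=iT_{01}(b\otimes b),\qquad\st=T_{11}(b\otimes b),
\]
are thin. We write $\Theta$ also for $\Theta(b\otimes b)=\se-\st$. The three variables are invariant under time reflection combined with conjugation. Under $x\mapsto-x$, $\sg$ is odd while $\se$ and $\st$ are even. By \eqref{eq:ward}, at separated points
\begin{equation}\label{eq:cons}
\partial_\tau\se=-i\partial_x\sg,\qquad\partial_\tau\sg=-i\partial_x\st .
\end{equation}
In $L^N(\M)$ we thus have $\partial_t\se=-\partial_x\sg$ and $\partial_t\sg=-\partial_x\st$.

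We put $\varepsilon=\av\se$, $p=\av\st$ and $w=\varepsilon+p$. These do not depend on $r$ or $b$, and $\theta=\varepsilon-p$. We write $\aav{X_1;\dots;X_k}$ for the cumulant of thin variables, translated into disjoint time strips and integrated over all spatial positions but one.

\begin{proposition}\label{pr:thermo}
For $X,Y\in\{\se,\sg,\st\}$,
\begin{gather}
\aav{\se;X}=-\partial_\beta\av X,\qquad\aav{\se;X;Y}=-\partial_\beta\aav{X;Y},\label{eq:th1}\\
\aav{\sg;\sg}=\aav{\st;\se}=w/\beta,\qquad\aav{\sg;\sg;\Theta}=-\theta'/\beta .\label{eq:th2}
\end{gather}
In \eqref{eq:th1}, the arc from $X$ to $Y$ which does not contain $\se$ is kept fixed. The functions $\varepsilon$ and $p$ are real analytic, and $w$, $\chi=-\varepsilon'$ and $c^2=p'/\varepsilon'$ are strictly positive.
\end{proposition}
\begin{proof}
Let $F$ be a cylinder function supported outside the strip $|\tau-\tau_0|\le\beta/4N$. Let $\tilde\tau$ be the $\beta$-periodic function with $\tilde\tau'=1-\beta b(\tau-\tau_0)$ which equals $\tau$ on the complementary interval. We apply \eqref{eq:ward} to $F-\av F$ and to the vector fields $(\tilde\tau,x)$ and $(-x,\tilde\tau)$, cut off at large $|x|$. Exponential clustering allows us to remove the cut-off, and we find
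\begin{align}
\av{\delta_{(\tau,x)}F}&=-\int\av{\Theta(z);F}\,dz+\beta\int\av{\se_{\tau_0,x};F}\,dx,\label{eq:dil}\\
\av{\delta_{(-x,\tau)}F}&=i\beta\int\av{\sg_{\tau_0,x};F}\,dx .\label{eq:rot}
\end{align}
By \eqref{eq:scaling}, equation \eqref{eq:dil} says that $\partial_\beta\av F=-\int\av{\se_{\tau_0,x};F}\,dx$. This identity and \eqref{eq:rot} hold for products of the $T^\kappa(f_i)$, which are integrals of cylinder functions. For factors in disjoint strips we make the replacement \eqref{eq:tt} and let $\kappa\to0$. The convergence and the clustering are locally uniform in $\beta$, so \eqref{eq:th1} follows.

Since $\rho$ is radial, $T^\kappa$ transforms as a tensor under rotations. With $\mathcal R=\tau\partial_x-x\partial_\tau$, the derivation in \eqref{eq:rot} therefore acts on the unsmeared fields by $\Theta\mapsto\mathcal R\Theta$ and $\sg\mapsto\mathcal R\sg+i(\se+\st)$. The choice $F=\sg$ gives $\beta\aav{\sg;\sg}=w$. Applying \eqref{eq:rot} to the cumulant of $\sg$ and $\Theta$ gives
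\[
i\beta\aav{\sg;\sg;\Theta}=\int dx\,\mathcal R\av{\sg_{\tau,x};\Theta}+i\aav{\se+\st;\Theta}.
\]
By \eqref{eq:cons} and an integration by parts, the integral equals $-i\aav{\st;\Theta}$. Hence $\beta\aav{\sg;\sg;\Theta}=\aav{\se;\Theta}=-\theta'$. Next, $\partial_\tau\av{\sg_{\tau,x};\se}$ can be computed by applying \eqref{eq:cons} to either factor. This yields $\partial_x\av{\st_{\tau,x};\se}=\partial_x\av{\sg_{\tau,x};\sg}$. Both correlations vanish at infinity, so they are equal, and \eqref{eq:th2} is proved.

In particular $p'=-w/\beta$, that is, $\theta=-\beta p'-2p$. By Proposition \ref{pr:theta}, $p$ and $\varepsilon$ are analytic. Taking the time separation $\beta/2$ we see that $\chi=\mu_\se(\R)\geq0$ and $w/\beta=\mu_\sg(\R)\geq0$. Thus $w'=-\chi-w/\beta\le0$. If $w$ vanished at one point, it would vanish at all larger $\beta$ and hence identically. Then $p$ and $\theta$ would be constant, contrary to Proposition \ref{pr:theta}. So $w>0$. Finally, $(w/\beta)^2=\aav{\st;\se}^2\le\chi\,\mu_\st(\R)$ shows that $\chi>0$, and $c^2=w/\beta\chi>0$.
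\end{proof}

\subsection{Sound waves and their lifetime}

Let $\su$ and $\sj$ be the centred versions of $\se+\sg/c$ and $(\st-c^2\se)/c$. They are the right moving {\bf sound mode} and its current in the co-moving frame, since in $L^N(\M)$
\begin{equation}\label{eq:sound}
(\partial_t+c\,\partial_x)\su=-\partial_x\sj .
\end{equation}
We define the {\bf coupling} by $G:=c\,\aav{\sj;\su;\su}$. It is shown in section \ref{sec:G} to be given by \eqref{eq:G}.

The spectral measure of $\sj$ is essentially the measure $\mu$ of \eqref{eq:C}. Indeed, $c\,\sj$ is the centred version of $(1-c^2)\se-\Theta$. Conservation of energy and \eqref{eq:th1} give $\mu_\se=\chi\delta_0$ and $\mu_{\se\Theta}=-\theta'\delta_0=\chi(1-c^2)\delta_0$. Hence $c^2\mu_\sj=\mu_\Theta-\chi(1-c^2)^2\delta_0$. The integral in \eqref{eq:C} means $\int W_{XX}(t,x)\,dx$ for the sharp-time variable $X=\int b(x)\Theta(0,x)\,dx$, which is local \cite{GJ05}. Smearing in $\tau$ multiplies $[X]_2$ by $\tilde b(L)$, where $\tilde b(E)=\int b(\tau)e^{-\tau E}d\tau$. As $\tilde b(0)=1$, we conclude that
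\begin{equation}\label{eq:mu}
c^2\mu_\sj=\tilde b^{\,2}\mu .
\end{equation}
In particular $\mu\geq0$, and $\mu$ and $\mu_\sj$ are comparable on $[-1,1]$.

\bigskip
Fix a real $f\in C_0^\infty(-1,1)$ with $\int f^2=1$. For $\ell\geq1$ put $f_\ell=\ell^{-1/2}f(\cdot/\ell)$ and
\[
u=\su(f_\ell),\qquad J=\sj(\ell f_\ell'),\qquad Y=u\star u,\qquad Z=J\star u+u\star J .
\]
From now on constants do not depend on $\ell$ or $t$. By \eqref{eq:moments} and \eqref{eq:contr}, $\|u\|_{(N)}$ and $\|J\|_{(N)}$ are bounded. The vectors $Y$ and $Z$ come from Euclidean variables which are bounded in $L^2(\nu)$ and supported in $|x|\le C\ell$. With $\sigma_t=\alpha_{t,ct}$, equation \eqref{eq:sound} gives
\begin{equation}\label{eq:evol}
\frac d{dt}\sigma_tu=\frac1\ell\,\sigma_tJ,\qquad\frac d{dt}\sigma_tY=\frac1\ell\,\sigma_tZ .
\end{equation}
The spatial part of $\sigma_t$ disappears upon integration over $x$. Together with \eqref{eq:cone} this yields
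\begin{equation}\label{eq:YZ}
\mu_Y(\R)+\mu_Z(\R)\le C\ell,\qquad E^2\mu_Y(dE)=\ell^{-2}\mu_Z(dE).
\end{equation}
Moreover,
\begin{equation}\label{eq:overlap}
\mu_{\sj Y}(\R)=\int dx_1dx_2\,\av{\sj_{\beta/2,0};\su_{-\beta/8,x_1};\su_{\beta/8,x_2}}\int f_\ell(x_1-x)f_\ell(x_2-x)\,dx\ \longrightarrow\ \frac Gc
\end{equation}
as $\ell\to\infty$, because the cumulant is integrable and the last integral is bounded by $1$ and tends to $1$.

The next proposition bounds the low frequency part of $Z$ by time averages of the current. Let
\[
\bar J_t=\frac1t\int_0^t\sigma_sJ\,ds,\qquad\eta_\ell(t)=\|\bar J_t\|_{(2)} .
\]
Writing $m_k=\mu_{\sj\sj}(\cdot|k)$ and $\sinc y=(\sin y)/y$, we have
\begin{equation}\label{eq:eta}
\eta_\ell(t)^2=\int\frac{dk}{2\pi}\,\ell\,|\widehat{f'}(\ell k)|^2\int\sinc^2\Big(\frac{t(E+ck)}2\Big)\,m_k(dE).
\end{equation}

\begin{proposition}\label{pr:Z}
For $1\le t\le\ell$,
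\[
\mu_Z\big([-1/t,1/t]\big)\le C\ell\Big(\eta_\ell(t)^{1-\vartheta}+\sup_{0<s\le t}\frac s\ell\,\eta_\ell(s)^{1-\vartheta}\Big)^2+Ce^{-\gamma\ell}.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:evol}, $\sigma_su=u+(s/\ell)\bar J_s$. Therefore
\[
\frac1t\int_0^t\sigma_s(J\star u)\,ds=\bar J_t\star u+\frac1t\int_0^t\frac s\ell\,(\sigma_sJ)\star\bar J_s\,ds ,
\]
and similarly for $u\star J$. We apply Proposition \ref{pr:product} to each product, with $\bar J$ in the role of $X$. All factors are bounded in $L^N(\M)$, because $\sigma_s$ is isometric. Hence the norm of the vector
\[
\xi=e^{-L^2}\frac1t\int_0^t\sigma_sZ\,ds
\]
is at most $C$ times the bracket in the statement. On the other hand,
\[
\mu_Z\big([-1/t,1/t]\big)\le C\int e^{-2E^2}\sinc^2(tE/2)\,\mu_Z(dE)=C\int dx\,(\xi,\alpha_{0,x}\xi).
\]
For a constant $V$, the region $|x|\le V\ell$ contributes at most $2V\ell\|\xi\|^2$ to the last integral. The integrand is an average of $W_{ZZ}(s+t',x+cs)$ over $|s|\le\ell$ and over $t'$ with a Gaussian weight. Note that $Z$ is centred by \eqref{eq:evol}. By \eqref{eq:cone} the integrand is bounded by $Ce^{-\gamma(|x|-V_0\ell)}$ for some constant $V_0$. We take $V=V_0+1$.
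\end{proof}

Formula \eqref{eq:eta} involves wave numbers of order $1/\ell$, whereas the viscosity only involves $k=0$. The light cone allows us to pass from one to the other without loss.

\begin{proposition}\label{pr:k}
Let $0<a<1$ and suppose that $m_0([-\Omega,\Omega])\le C\Omega^a$ for all $\Omega>0$. Then
\[
\Phi(\Omega):=\sup_{|k|\le\Omega}m_k([-\Omega,\Omega])\le C'\Omega^a\qquad\text{for all }\Omega>0,
\]
and $\eta_\ell(t)^2\le C't^{-a}$ for $0<t\le\ell$.
\end{proposition}
\begin{proof}
The function $\Phi$ is bounded, so $\Lambda(\Omega)=\sup_{\Omega'\geq\Omega}\Phi(\Omega')/\Omega'^a$ is finite. Choose a Schwartz function $\psi\geq0$ with $\psi\geq1$ on $[-1,1]$ and with compactly supported Fourier transform. For $\Omega\le1$ put
\[
h(k)=\int\psi(E/\Omega)\,m_k(dE)\geq0 .
\]
A dyadic decomposition in $E$ gives
\begin{equation}\label{eq:h}
h(0)\le C\Omega^a,\qquad h(k)\le C\Lambda(\Omega)(\Omega+|k|)^a .
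\end{equation}
The function $h$ is the spatial Fourier transform of an average of $W_{\sj\sj}(t,x)$ over $|t|\le C/\Omega$. By \eqref{eq:cone}, this average is bounded by $Ce^{-\gamma|x|/2}$ for $|x|\geq V/\Omega$, with $V$ independent of $\Omega$. We insert a smooth cut-off function of $\Omega x$ which equals $1$ for $|x|\le V/\Omega$. This gives
\[
h''(k)=\Omega^{-3}\int\varphi\Big(\frac{k-k'}\Omega\Big)h(k')\,dk'+O(1)
\]
with a fixed Schwartz function $\varphi$. By \eqref{eq:h}, $|h''(k)|\le C\Omega^{a-2}(1+\Lambda(\Omega))$ for $|k|\le\Omega$.

Let $0<\delta<1$ and $|k|\le\delta\Omega$. Positivity of $h$ and Taylor's formula give
\[
h(k)\le h(k)+h(-k)\le2h(0)+k^2\sup_{|k'|\le\Omega}|h''(k')|\le C\Omega^a\big(1+\delta^2\Lambda(\Omega)\big).
\]
The right hand side thus bounds $\Phi(\delta\Omega)$. We fix $\delta$ so that $C\delta^{2-a}\le1/2$. Since $\Lambda$ is non-increasing, we obtain $\Lambda(\delta\Omega)\le C_\delta+\frac12\Lambda(\Omega)$ for all $\Omega\le1$. By iteration $\Lambda$ is bounded, which is the first claim.

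Put $\Omega_0=1/t+2(1+c)|k|$. For $|E|\geq\Omega_0$, the integrand of the inner integral in \eqref{eq:eta} is at most $C(tE)^{-2}$. By the first claim and a dyadic decomposition, that integral is at most $C\Omega_0^a$. Hence $\eta_\ell(t)^2\le C(t^{-a}+\ell^{-a})$.
\end{proof}

\subsection{Divergence of the Kubo formula}

\begin{theorem}\label{th:div}
If $G(\beta)\neq0$, then $\lim_{\lambda\downarrow0}\zeta(\lambda)=\infty$.
\end{theorem}
\begin{proof}
If $\mu(\{0\})>0$ the claim is immediate from \eqref{eq:zeta}, so we assume $\mu(\{0\})=0$. The inner integral in \eqref{eq:eta} is bounded and continuous in $k$. Hence
\[
\lim_{t\to\infty}\lim_{\ell\to\infty}\eta_\ell(t)^2=\|f'\|_2^2\,\mu_\sj(\{0\})=0 .
\]
Let $\delta>0$. By Proposition \ref{pr:Z} we can fix $t\geq1$ so that, with $I=[-1/t,1/t]$, we have $\mu_Z(I)\le\delta^2\ell$ for all large $\ell$. By the Schwarz inequality and \eqref{eq:YZ}, $|\mu_{\sj Y}(\R\setminus I)|\le Ct\ell^{-1/2}$. Thus $\mu_{\sj Y}(I)\to G/c$ by \eqref{eq:overlap}. On the other hand, by \eqref{eq:mu} and \eqref{eq:YZ},
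\[
|\mu_{\sj Y}(I)|^2\le\int_I\frac\lambda{\lambda^2+E^2}\,\mu_\sj(dE)\int_I\frac{\lambda^2+E^2}\lambda\,\mu_Y(dE)\le C\,\zeta(\lambda)\Big(\lambda\ell+\frac{\delta^2}{\lambda\ell}\Big),
\]
with $C$ independent of $\delta$. We choose $\ell=\delta/\lambda$ and let $\lambda\downarrow0$. It follows that $\liminf\zeta(\lambda)\geq G^2/(2Cc^2\delta)$. Since $\delta$ is arbitrary, the theorem is proved.
\end{proof}

\begin{theorem}\label{th:power}
If $G(\beta)\neq0$, then for every $a>\sqrt3-1$
\[
\limsup_{\Omega\downarrow0}\frac{\mu([-\Omega,\Omega])}{\Omega^a}=\infty,\qquad\limsup_{\lambda\downarrow0}\lambda^{1-a}\zeta(\lambda)=\infty,\qquad\limsup_{t\to\infty}t^a|\mathcal C(t)|=\infty .
\]
\end{theorem}
\begin{proof}
We may take $a<1$. If $\mathcal C(t)=O(t^{-a})$, then $\zeta(\lambda)=O(\lambda^{a-1})$. Also $\beta\mu([-\lambda,\lambda])\le2\lambda\zeta(\lambda)$. It is therefore enough to prove the first statement. Suppose that it fails.

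The condition $a>\sqrt3-1$ means $a(1+a/2)>1$. We choose $N$ so large that $a'=a(1-\vartheta)$ still satisfies $a(1+a'/2)>1$. This choice affects neither $\mu$ nor, by \eqref{eq:G}, the coupling $G$. By \eqref{eq:mu}, $\mu_\sj([-\Omega,\Omega])\le C\Omega^a$ for all $\Omega>0$. Propositions \ref{pr:Z} and \ref{pr:k} then give
\[
\mu_Z([-\Omega,\Omega])\le C\ell\,(\Omega+1/\ell)^{a'}
\]
for $1/\ell\le\Omega\le1$. The same bound holds for smaller $\Omega$ by monotonicity and for larger $\Omega$ by \eqref{eq:YZ}.

Let $\Omega_0=\ell^{-1-a'/2}$ and $\Omega_i=2^i\Omega_0$. We split the real line into $|E|\le\Omega_0$ and the shells $\Omega_i<|E|\le\Omega_{i+1}$, and use the Schwarz inequality and \eqref{eq:YZ} on each piece:
\[
|\mu_{\sj Y}(\R)|\le C\,\Omega_0^{a/2}\ell^{1/2}+C\sum_{i\geq0}\Omega_i^{a/2}\,\frac{\ell^{1/2}\big(\Omega_i^{a'/2}+\ell^{-a'/2}\big)}{\ell\,\Omega_i}.
\]
As $a+a'<2$, the sum is bounded by a constant times its first term. Since $\Omega_0\le1/\ell$ and $\ell\Omega_0=\ell^{-a'/2}$, we obtain
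\[
|\mu_{\sj Y}(\R)|\le C\,\Omega_0^{a/2}\ell^{1/2}=C\,\ell^{\frac12(1-a(1+a'/2))}\longrightarrow0 .
\]
This contradicts \eqref{eq:overlap}.
\end{proof}

\section{Computation of the coupling}\label{sec:G}

It remains to express $G$ through the equation of state and to show that it does not vanish identically. It measures the nonlinearity of sound which is responsible, in the heuristic theory \cite{Sp14,DFKW22}, for the exponent $2/3$.

\begin{theorem}\label{th:G}
The coupling $G=c\,\aav{\sj;\su;\su}$ is given by \eqref{eq:G}. It is real analytic, and its zeros form a discrete subset of $(0,\infty)$.
\end{theorem}
\begin{proof}
Cumulants containing a single $\sg$ vanish by parity, so
\[
G=\aav{\st-c^2\se;\se;\se}+c^{-2}\aav{\st-c^2\se;\sg;\sg}.
\]
By Proposition \ref{pr:thermo}, the first term is $p''-c^2\varepsilon''$, and $\aav{\se;\sg;\sg}=-(w/\beta)'=p''$. Using $\st=\se-\Theta$ and $\theta=-\beta p'-2p$, we also have
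\[
\aav{\st;\sg;\sg}=p''+\frac{\theta'}\beta=-\frac{3p'}\beta=\frac{3c^2\chi}\beta .
\]
Hence $G=c^2\chi'+3\chi/\beta$. We differentiate $c^2\chi=w/\beta$ and use $w'=-(1+c^2)\chi$. This gives $c^2\chi'=-(1+2c^2)\chi/\beta-(c^2)'\chi$, so that
\[
G=\chi\Big(\frac{2(1-c^2)}\beta-(c^2)'\Big),
\]
which is \eqref{eq:G}. Analyticity follows from Proposition \ref{pr:thermo}.

Suppose that $G$ vanishes identically. Then $c^2=1-A/\beta^2$ for a constant $A$. Since $c^2>0$ at all temperatures, $A\le0$. Therefore $\theta'=-\chi(1-c^2)\geq0$, and $\theta$ is bounded above as $\beta\to0$. This contradicts Proposition \ref{pr:theta}. An analytic function which is not identically zero has isolated zeros.
\end{proof}

Theorems \ref{th:div}, \ref{th:power} and \ref{th:G} together prove \eqref{eq:main}. We close with three comments.

\begin{enumerate}
\item Outside a discrete set of temperatures, no $P(\phi)_2$ model has a finite bulk viscosity. The failure of clustering in time found perturbatively for spatially integrated Wick polynomials \cite{DFP18,BDP20} thus has an exact counterpart. Even after the component along the energy is removed, the correlation function of $\Theta$ is not integrable in time.

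\item A condition such as $G\neq0$ cannot be dispensed with in a general two-dimensional theory. In a conformal theory $c=1$, so $G=0$, and there $\Theta$ and $\zeta$ vanish.

\item Our results are lower bounds. They do not decide whether $\mu$ has an atom at zero, which would signal an additional conserved quantity, nor what happens at the zeros of $G$. The power law is obtained along a sequence of times, and the range of exponents between $2/3$ and $\sqrt3-1$ remains open. The loss comes from the restriction $t\le\ell$ in Propositions \ref{pr:Z} and \ref{pr:k}.
\end{enumerate}

\begin{thebibliography}{DFKW22}

\bibitem[AW70]{AW70} B.~J.~Alder, T.~E.~Wainwright, {\it ``Decay of the velocity autocorrelation function,''} Phys.\ Rev.\ A {\bf 1}, 18 (1970)

\bibitem[BBO06]{BBO06} G.~Basile, C.~Bernardin, S.~Olla, {\it ``Momentum conserving model with anomalous thermal conductivity in low dimensional systems,''} Phys.\ Rev.\ Lett.\ {\bf 96}, 204303 (2006)

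\bibitem[BDP20]{BDP20} J.~Braga de G\'oes Vasconcellos, N.~Drago, N.~Pinamonti, {\it ``Equilibrium states in Thermal Field Theory and in Algebraic Quantum Field Theory,''} Ann.\ Henri Poincar\'e {\bf 21}, 1 (2020)

\bibitem[DFKW22]{DFKW22} L.~V.~Delacr\'etaz, A.~L.~Fitzpatrick, E.~Katz, M.~T.~Walters, {\it ``Thermalization and hydrodynamics of two-dimensional quantum field theories,''} SciPost Phys.\ {\bf 12}, 119 (2022)

\bibitem[Do22a]{Do22a} B.~Doyon, {\it ``Diffusion and superdiffusion from hydrodynamic projections,''} J.\ Stat.\ Phys.\ {\bf 186}, 25 (2022)

\bibitem[Do22b]{Do22b} B.~Doyon, {\it ``Hydrodynamic projections and the emergence of linearised Euler equations in one-dimensional isolated systems,''} Commun.\ Math.\ Phys.\ {\bf 391}, 293 (2022), arXiv:2011.00611

\bibitem[DFP18]{DFP18} N.~Drago, F.~Faldino, N.~Pinamonti, {\it ``On the stability of KMS states in perturbative algebraic quantum field theories,''} Commun.\ Math.\ Phys.\ {\bf 357}, 267 (2018)

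\bibitem[FNS77]{FNS77} D.~Forster, D.~R.~Nelson, M.~J.~Stephen, {\it ``Large-distance and long-time properties of a randomly stirred fluid,''} Phys.\ Rev.\ A {\bf 16}, 732 (1977)

\bibitem[FL14]{FL14} K.~Fredenhagen, F.~Lindner, {\it ``Construction of KMS states in perturbative QFT and renormalized Hamiltonian dynamics,''} Commun.\ Math.\ Phys.\ {\bf 332}, 895 (2014)

\bibitem[GJ05]{GJ05} C.~G\'erard, C.~D.~J\"akel, {\it ``Thermal quantum fields without cut-offs in 1+1 space-time dimensions,''} J.\ Funct.\ Anal.\ {\bf 220}, 157 (2005), arXiv:math-ph/0403048

\bibitem[GJ87]{GJ87} J.~Glimm, A.~Jaffe, {\it ``Quantum Physics. A Functional Integral Point of View,''} 2nd ed., Springer, New York (1987)

\bibitem[HK74]{HK74} R.~H\o egh-Krohn, {\it ``Relativistic quantum statistical mechanics in two-dimensional space-time,''} Commun.\ Math.\ Phys.\ {\bf 38}, 195 (1974)

\bibitem[JR14]{JR14} C.~D.~J\"akel, F.~Robl, {\it ``The relativistic KMS condition for the thermal $n$-point functions of the $P(\phi)_2$ model,''} Commun.\ Math.\ Phys.\ {\bf 325}, 209 (2014), arXiv:1103.3609

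\bibitem[Je95]{Je95} S.~Jeon, {\it ``Hydrodynamic transport coefficients in relativistic scalar field theory,''} Phys.\ Rev.\ D {\bf 52}, 3591 (1995)

\bibitem[KL81]{KL81} A.~Klein, L.~J.~Landau, {\it ``Stochastic processes associated with KMS states,''} J.\ Funct.\ Anal.\ {\bf 42}, 368 (1981)

\bibitem[Ko84]{Ko84} H.~Kosaki, {\it ``Applications of the complex interpolation method to a von Neumann algebra: non-commutative $L^p$-spaces,''} J.\ Funct.\ Anal.\ {\bf 56}, 29 (1984)

\bibitem[Ku57]{Ku57} R.~Kubo, {\it ``Statistical-mechanical theory of irreversible processes. I,''} J.\ Phys.\ Soc.\ Japan {\bf 12}, 570 (1957)

\bibitem[LQSY04]{LQSY04} C.~Landim, J.~Quastel, M.~Salmhofer, H.-T.~Yau, {\it ``Superdiffusivity of asymmetric exclusion process in dimensions one and two,''} Commun.\ Math.\ Phys.\ {\bf 244}, 455 (2004)

\bibitem[Le00]{Le00} M.~Le Bellac, {\it ``Thermal Field Theory,''} Cambridge University Press (2000)

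\bibitem[MDY20]{MDY20} M.~Medenjak, J.~De Nardis, T.~Yoshimura, {\it ``Diffusion from convection,''} SciPost Phys.\ {\bf 9}, 075 (2020)

\bibitem[NR02]{NR02} O.~Narayan, S.~Ramaswamy, {\it ``Anomalous heat conduction in one-dimensional momentum-conserving systems,''} Phys.\ Rev.\ Lett.\ {\bf 89}, 200601 (2002)

\bibitem[PX03]{PX03} G.~Pisier, Q.~Xu, {\it ``Non-commutative $L^p$-spaces,''} in: Handbook of the Geometry of Banach Spaces, vol.~2, North-Holland, Amsterdam (2003)

\bibitem[Pr14]{Pr14} T.~Prosen, {\it ``Lower bounds on high-temperature diffusion constants from quadratically extensive almost-conserved operators,''} Phys.\ Rev.\ E {\bf 89}, 012142 (2014)

\bibitem[Si74]{Si74} B.~Simon, {\it ``The $P(\phi)_2$ Euclidean (Quantum) Field Theory,''} Princeton University Press (1974)

\bibitem[Sp14]{Sp14} H.~Spohn, {\it ``Nonlinear fluctuating hydrodynamics for anharmonic chains,''} J.\ Stat.\ Phys.\ {\bf 154}, 1191 (2014)

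\bibitem[vB12]{vB12} H.~van Beijeren, {\it ``Exact results for anomalous transport in one-dimensional Hamiltonian systems,''} Phys.\ Rev.\ Lett.\ {\bf 108}, 180601 (2012)

\end{thebibliography}
\end{document}
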